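\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfT}{\mathsf T}
\newcommand{\sfG}{\mathsf G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
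\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\mufloor}{\widehat\mu}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\TV}{TV}

\begin{document}

\title[3D Ising interfaces above a floor]{Sharp thresholds and limit shape for 3D Ising interfaces conditioned to stay above a floor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the interface of the low temperature Ising model in a cylinder of side-length $n$ in $\Z^3$ with Dobrushin's boundary conditions, conditioned to stay above height $-\sfh$. Gheissari and Lubetzky located the onset of entropic repulsion up to one undecided value of $\sfh$, and conjectured that for every $\sfh$ the interface concentrates on two explicit consecutive heights.

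We prove this conjecture and determine which height is selected. There are critical side-lengths $n_k$, expressed through a step free energy, such that for $(1+\epsilon)n_k\le n\le(1-\epsilon)n_{k+1}$ and every $\sfh\ge0$, most of the interface is at height $\max\{k-\sfh,0\}$. We also find the macroscopic shape of the interface: each layer is a square whose corners are rounded by a Wulff shape.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda_n$ be an $n\times n$ square of unit squares of $\Z^2$, called \emph{columns}, centered near the origin. Let $\mu_n^\mp$ be the Ising distribution on the cells of $\Lambda_n\times\R$, with boundary spins that are plus below height $0$ and minus above it. A configuration has weight $e^{-\beta\mathcal H}$, where $\mathcal H$ is the number of disagreeing pairs of adjacent cells, and $\beta$ is a large constant. The \emph{interface} $\cI$ is the unbounded connected component of the union of the closed faces separating disagreeing spins. Dobrushin~\cite{Dob} proved that $\cI$ is rigid: it is \emph{flat at height $0$} over most columns, meaning that over each of them it consists of a single face at that height.

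We study the interface conditioned to stay above a floor,
\[
\mufloor_n^\sfh=\mu_n^\mp\big(\,\cdot\mid \cI\subset\R^2\times[-\sfh,\infty)\big)\,,\qquad \sfh=0,1,2,\dots
\]
The floor forbids deep downward oscillations, and the interface may rise to make room for them. Let $e^{-\alpha_h}$ be the probability, under the infinite-volume limit of $\mu_n^\mp$, that a $*$-connected path of plus spins in the upper half-space joins the cell $(\frac12,\frac12,\frac12)$ to height $h-\frac12$. Put
\[
h_n^*=\inf\{h\ge1:\alpha_h>\log n-2\beta\}\,.
\]
Gheissari and Lubetzky~\cite[Thm.~1.1]{GL23} showed that most of the interface stays at height $0$ if $\sfh\ge h_n^*$, and that most of it is at height at least $h_n^*-\sfh-1$ if $\sfh<h_n^*-1$. They left the case $\sfh=h_n^*-1$ open when $\beta<ne^{-\alpha_{h_n^*}}<\beta^2$. They also conjectured that, in the repelled regime, the typical height is always $h_n^*-\sfh-1$ or $h_n^*-\sfh$.

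We prove the conjecture and locate the transitions. Two quantities enter. The first is the cost per column of a floor at depth $h$,
\begin{equation}\label{eq:pi}
\pi_h=-L_h^{-2}\log\mu_{L_h}^\mp\big(\cI\subset\R^2\times[-h,\infty)\big)\,,\qquad L_h=\lceil e^{\beta h}\rceil\,,
\end{equation}
which for large $h$ is within a factor $2$ of $e^{-\alpha_{h+1}}$. The second is the \emph{step free energy} $\tau$, the cost per unit length of a step of height one in the unconditioned interface. It is a norm on $\R^2$, constructed in Lemma~\ref{lem:tau}. Let $\cW=\{y:y\cdot\nu\le\tau(\nu)\text{ for all }\nu\}$ be its Wulff shape and $\tau_1=\tau((1,0))$. For large $k$, set
\begin{equation}\label{eq:nk}
\lambda_c=2\tau_1+\sqrt{|\cW|}\,,\qquad \lambda_{n,k}=n(\pi_{k-1}-\pi_k)\,,\qquad n_k=\frac{\lambda_c}{\pi_{k-1}-\pi_k}\,.
\end{equation}
We will see that $|\lambda_c-4\beta|$ and $|\log(n_{k+1}/n_k)-4\beta|$ are bounded by an absolute constant.

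\begin{theorem}\label{thm:height}
There exist $\beta_0,C>0$ such that for all $\beta>\beta_0$ and $\epsilon>0$ there is $c>0$ with the following property. For all large $n$ and every $\sfh\ge0$, with probability at least $1-e^{-cn}$ under $\mufloor_n^\sfh$:
\begin{enumerate}[(1)]
\item Over all but $e^{-2\beta}n^2$ columns, $\cI$ is flat at height $(h_n^*-\sfh-1)_+$ or $(h_n^*-\sfh)_+$.
\item If $(1+\epsilon)n_k\le n\le(1-\epsilon)n_{k+1}$, then over all but $(C/\beta)n^2$ columns, $\cI$ is flat at height $(k-\sfh)_+$.
\end{enumerate}
\end{theorem}

Thus an interface with a floor at depth $\sfh$ leaves height $0$ at side-length $(1+o(1))n_{\sfh+1}$. The theorem follows from a description of the whole surface. Erase from $\cI$ all of Dobrushin's walls (see \S\ref{sec:walls}) with fewer than $n^{1/100}$ faces, and let $u(x)$ be the height of the resulting interface over $x$. With $Q=[-\frac12,\frac12]^2$, let
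\[
A_k=\{x\in Q: u(nx)\ge k-\sfh\}
\]
be the rescaled region where the interface is at least $k$ above the floor. For $\lambda\ge2\tau_1$, let $K(\lambda)$ be the union of all translates of $\cW/\lambda$ that lie in $Q$. Write $A\approx_\epsilon A'$ if $|A\triangle A'|\le\epsilon$.

\begin{theorem}\label{thm:shape}
For all $\beta>\beta_0$ and $0<\epsilon<\frac14$ there is $c>0$ such that, for all large $n$ and every $\sfh\ge0$, with probability at least $1-e^{-cn}$ under $\mufloor_n^\sfh$ the following holds for all $k\ge h_n^*/2$. If $k\le\sfh$ then $A_k\approx_\epsilon Q$. If $k>\sfh$ then
\[
A_k\approx_\epsilon K(\lambda_{n,k})\ \text{ when } n\ge(1+\epsilon)n_k\,,\qquad A_k\approx_\epsilon\emptyset\ \text{ when } n\le(1-\epsilon)n_k\,,
\]
and for the remaining $n$, one of these two alternatives holds.
\end{theorem}

\begin{remark}
We have $|K(\lambda)|=1-(4\tau_1^2-|\cW|)/\lambda^2$. The transitions are therefore discontinuous: as soon as a layer appears, it covers a $1-O(1/\beta)$ fraction of the box. The $n_k$ and the shapes do not depend on $\sfh$.
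\end{remark}

\begin{remark}
We do not decide between the two alternatives when $n=(1+o(1))n_k$. The convergence is in area, and gives no information on fluctuations of the level lines. We also do not treat a floor made of plus boundary spins.
\end{remark}

\subsection{Related work}
Entropic repulsion of low temperature random surfaces was established by Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF}. For the solid-on-solid (SOS) model, Caputo, Lubetzky, Martinelli, Sly and Toninelli~\cite{CLMST} found the critical side-lengths and the limit shape; our theorems are the Ising analogues of theirs. Chen and Lubetzky~\cite{CL} recently obtained the limit shape for the Discrete Gaussian model, with a bound on the critical window. The variational problem behind these shapes was solved by Schonmann and Shlosman~\cite{SS}. Ioffe and Shlosman~\cite{IS} studied the formation of layers in an effective model of the 3D Ising interface.

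For the 3D Ising model itself, the height oscillations without a floor were analyzed in~\cite{GLtight,GLdmp}, which~\cite{GL23} builds on. Chen, Gheissari and Lubetzky~\cite{CGL} treated Ising and Potts interfaces above a floor of boundary spins. They confined the typical height to an interval $[(1-\epsilon_\beta)h,h]$ with $h\asymp\log n$ explicit, and their upper bound goes through a comparison with a conditioned interface. To our knowledge, neither the transition points nor a limit shape was known for either kind of floor. The step free energy of the 3D Ising interface was constructed by Miracle-Sol\'e~\cite{MS} through step boundary conditions. We use a different definition, and do not need to compare the two.

\subsection{Proof ideas}
In the SOS model one can lower a single level line, and the measure with a floor satisfies the FKG lattice condition. Neither tool is available here. One wall may carry order $\log n$ level lines at a cost of order $n\log n$, whereas the transition is decided at order $n$. As explained in~\cite[\S6]{GL23}, there is no evident way to remove one level from such a wall. We avoid doing so by passing the top levels to a second, independent interface that has no floor.

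\subsubsection*{The floor as a potential}
Where the interface is at a height $h$ not too close to the floor, the floor acts as a weight of about $e^{-\pi_h}$ per column. We show that the constraint there can be traded for this weight, and later restored, with an error of $e^{o(n)}$. In the small region where the interface is low, we keep the constraint and never analyze it. The tools are the wall aggregates of~\cite{HKZ} and one step of Pirogov--Sinai theory~\cite{Zah}.

\subsubsection*{Sorting}
Given two configurations, we exchange their spins on the large clusters where the first is plus and the second is minus. This is cluster swapping, in the spirit of van den Berg~\cite{vdB} and Sheffield~\cite{She}. It replaces the profiles $(u,u')$ by $(u\wedge u',u\vee u')$ at a cost of $e^{o(n)}$, however complicated the walls are. It can also be done inside a subdomain, at a cost governed by $(u-u')_+$ near its boundary.

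\subsubsection*{Large deviations without a floor}
Sorting alone yields the existence of $\tau$ and bounds of Wulff type, in the $L^1$ framework of~\cite{Bod,CP}. Two copies of a step can be sorted into thin strips, and strips can be cut, moved and joined. To show that steps are not attracted to the sides of the box, we use van Beijeren's reflection~\cite{vB} and an absolute-value FKG argument as in~\cite{LO}. Finally, we sort the conditioned interface against a floorless one with the optimal shape. If the former had the wrong shape, the latter would end up with a shape that is too costly.

\subsection{Outline of paper}
Section~\ref{sec:prelim} contains the polymer representation and a coarse graining. Section~\ref{sec:floor} replaces the floor by a potential, and Section~\ref{sec:sort} develops sorting. Section~\ref{sec:ldp} treats the floorless interface. Section~\ref{sec:main} proves Theorems~\ref{thm:height} and~\ref{thm:shape}.

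\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
A cell is written $(x,z)$, where $x$ is a column and $z\in\Z+\frac12$ is its \emph{layer}. A \emph{box} $\Lambda$ is a square of columns, and $\mu_\Lambda^k$ is the Ising measure over $\Lambda$ with boundary spins that are plus below height $k$ and minus above it. Functions of columns are viewed as functions on $\R^2$. For cells and columns, ``connected'' refers to nearest neighbors, ``$*$-connected'' to sharing a vertex, and diameters are in $\ell^\infty$.

The letter $C$ denotes absolute constants and $C_\beta$ constants depending only on $\beta$. Constants $c$ and those implicit in $O(\cdot)$ may also depend on fixed geometric data. Throughout, $\beta$ and then $n$ are large, and
\[
r=\lceil n^{1/100}\rceil\,,\qquad \ell=100r\,,\qquad m=n^{0.991}\,,\qquad h_0=\lfloor (40\beta)^{-1}\log n\rfloor\,.
\]
All boxes lie in a square of side $O(n)$, and all boundary heights are $O(\log n)$, unless stated otherwise. A quantity is \emph{negligible}, written $\negl$, if it is at most $e^{-cn\log^2n}$.

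\subsection{Walls and the profile}\label{sec:walls}
A \emph{contour} is a connected component of the union of the closed faces between disagreeing spins. The bounded contours are \emph{bubbles}, and $\sigma^\circ$ is the configuration obtained from $\sigma$ by erasing them. Two cells with the same spin that share a vertex lie on the same side of every contour. Hence so does each $*$-cluster of equal spins. Given $\cI$, the bubbles form a hard-core gas in which a bubble with $j$ faces has weight $e^{-\beta j}$.

We recall Dobrushin's decomposition~\cite{Dob}; see also~\cite[\S2]{GL23}. A horizontal face of $\cI$ that is the only one over its column is a \emph{ceiling face}. The \emph{walls} are the connected components of the remaining faces. After a vertical shift, each wall is the only wall of some interface, and is then called \emph{standard}. Interfaces correspond bijectively to families of standard walls with disjoint closed projections. The \emph{hull} of a connected planar set is its union with the bounded components of its complement, and the hull of a wall is that of its projection. Erasing a wall does not change $\cI$ outside its hull, and shifts $\cI$ vertically over each component of the complement of its projection.

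A wall $W$ with $|W|$ faces adds $\fm(W)\ge|W|/2$ faces to the flat interface, and $\fm(W)$ is at least its number of vertical faces. In particular, an interface that reaches depth $d$ has $\sum_W\fm(W)\ge4d$.

Call $W$ \emph{big} if $|W|\ge r$ and \emph{small} otherwise. Let $\phi_W(x)$ be the signed volume, over the column $x$, between the plane and the interface whose only wall is $W$. The \emph{profile} of $\sigma\sim\mu_\Lambda^k$ and the size of its big walls are
\[
u=k+\sum_{W\text{ big}}\phi_W\,,\qquad \sfT=\sum_{W\text{ big}}|W|\,.
\]
This is the function $u$ of the introduction. Off the projections of big walls and the hulls of small ones, $\cI$ is flat at height $u$. Writing $\TV$ for the lattice total variation, the isoperimetric inequality gives
\begin{equation}\label{eq:sob}
\|u-k\|_2\le\TV(u)\le\sum_{W\text{ big}}\fm(W)\le\sfT\,,\qquad \|\phi_W\|_1\le|W|^2\,.
\end{equation}

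\subsection{A polymer representation}
For a hard-core gas $\Gamma$ with weights $\zeta\ge0$, any function $f\ge0$ and any set $\cS$ of particles,
\begin{equation}\label{eq:gas}
\E\, e^{\sum_{\gamma\in\Gamma}f(\gamma)}\le\exp\Big(\sum_\gamma\zeta(\gamma)(e^{f(\gamma)}-1)\Big)\,,\qquad \P(\Gamma\cap\cS=\emptyset)\ge\exp\Big(-\sum_{\gamma\in\cS}\zeta(\gamma)\Big)\,.
\end{equation}
A \emph{decoration} is a finite $*$-connected set $X$ of columns. A \emph{polymer} $\gamma$ is a nonempty family of standard walls with disjoint projections, together with a set of decorations, such that the union of the projections and decorations (its \emph{support}) is connected. Put $\fm(\gamma)=\sum\fm(W)$ and $|\gamma|=\sum|W|+\sum|X|$, and let $\hat\gamma$ be the hull of the support. Polymers are compatible if their supports are disjoint. Polymers and bubbles are \emph{big} if their size is at least $r$, and \emph{small} otherwise.

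\begin{lemma}\label{lem:polymer}
The walls of $\cI\sim\mu_\Lambda^k$ are distributed as the walls of a hard-core gas $\Gamma$ of polymers with weights $\zeta\ge0$. For polymers supported in $\Lambda$, the weight is translation invariant and does not depend on $\Lambda$. A single undecorated wall has weight at least $e^{-(\beta+1)|W|}$. For every vertex $p$ of $\Z^2$,
\begin{equation}\label{eq:S}
\sum_{\gamma:\,p\in\hat\gamma}\zeta(\gamma)e^{(\beta-C)\fm(\gamma)+4|\gamma|}\le1\,.
\end{equation}
\end{lemma}

\begin{proof}
The cluster expansion~\cite{KP} for the bubbles gives
\[
\mu_\Lambda^k(\cI)\propto\exp\Big(-\beta\sum_W\fm(W)-\sum_{\cC\cap\cI\ne\emptyset}\Phi(\cC)\Big)\,.
\]
Here $\cC$ runs over connected finite unions of bounded contours in $\Lambda\times\R$, the function $\Phi$ is translation invariant, and $\sum_{\cC\ni q}|\Phi(\cC)|e^{(\beta-C)|\cC|}\le1$ for each vertex $q$. For a decoration $X$, let $\Psi(X)$ be the sum of $-\Phi(\cC)$ over those $\cC$ that project onto $X$ and meet $\cI$, minus the same sum for the flat interface. Let $N(X)$ be the number of wall faces whose projection meets $X$. By vertical invariance, $\Psi(X)$ depends only on the standard walls that meet $X$, and vanishes if there are none. Since $|\cC|\ge2|X|$, we have $|\Psi(X)|\le N(X)e^{-\beta|X|}$.

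Write $e^{\Psi(X)}=\exp(-N(X)e^{-\beta|X|})(1+\psi(X))$. Using $e^a-1\le\theta e^{a/\theta}$ with $\theta=e^{-\beta|X|/2}$,
\[
0\le\psi(X)\le e^{-\beta|X|/2}\exp\big(2N(X)e^{-\beta|X|/2}\big)\,.
\]
The product of $\exp(-N(X)e^{-\beta|X|})$ over all $X\subset\R^2$ is a product over wall faces of translation invariant factors in $[e^{-1},1]$. Expanding $\prod_X(1+\psi(X))$ and grouping into connected components gives the gas, with
\[
\zeta(\gamma)\le\exp\Big(-\beta\fm(\gamma)+\sum|W|-\tfrac\beta2\sum|X|\Big)\,.
\]
At most $C^j$ polymers of size $j$ have $p\in\hat\gamma$, so~\eqref{eq:S} follows.
\end{proof}

We always realize $\Gamma$ and the bubbles as conditionally independent given $\cI$. From~\eqref{eq:gas} and~\eqref{eq:S}, for any vertices $p_1,\dots,p_j$,
\begin{gather}
\E\exp\Big(\sum_{\gamma\in\Gamma\text{ big}}\big[(\beta-C)\fm(\gamma)+|\gamma|\big]\Big)\le2\,,\label{eq:big}\\
\P\Big(\sum\{\fm(\gamma):\gamma\in\Gamma,\ \hat\gamma\text{ contains some }p_i\}\ge s\Big)\le e^{j-(\beta-C)s}\,.\label{eq:depth}
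\end{gather}
In particular, the interface reaches depth $d$ over a given vertex with probability at most $e^{1-(4\beta-C)d}$. These bounds also hold for the gas restricted to any subset of the polymers. Analogous bounds hold, given $\cI$, for the bubbles that meet the \emph{slab} $\R^2\times[-n^2,n^2]$.

Next, let $Y$ be a set of columns, and let $f(\gamma)=r^{-1}\sum|W|^2$, summed over the small walls of $\gamma$ that meet $Y$. Then $e^{f(\gamma)}-1\le r^{-1}|\gamma|^2e^{|\gamma|}$. Since $\fm(\gamma)\ge4$,
\begin{equation}\label{eq:small}
\E\exp\Big(r^{-1}\sum\{|W|^2: W\text{ small, meeting }Y\}\Big)\le\exp\big(e^{-4\beta+C}|Y|/r\big)\,.
\end{equation}

\subsection{Good blocks}
Tile the plane by $\ell\times\ell$ \emph{blocks}. For a block $B$, let $B^\circ$ and $B^+$ be the concentric squares of sides $2\ell$ and $3\ell$. Let $\sigma\sim\mu_\Lambda^k$ and $\sigma'\sim\mu_{\Lambda'}^{k'}$ be independent, and \emph{mark} each edge between adjacent cells independently with probability $e^{-2\beta}$. Primes indicate objects belonging to $\sigma'$. Given two layers $z,z'$, a column $x$ is a \emph{defect} if it meets the projection of a wall of $\cI$ or $\cI'$, or if $(x,z)$ or $(x,z')$ meets a bubble of $\sigma$ or $\sigma'$ or is an endpoint of a marked edge.

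\begin{definition}
A block $B$ is \emph{good} if:
\begin{enumerate}[(a)]
\item $B^+$ meets the projection of no big wall, and of no big bubble that meets the slab;
\item for all layers $z,z'$ in the slab, $B^+$ contains no $*$-connected set of $r$ defects;
\item in each interface, the small walls meeting $B^+$ have $\sum|W|^2\le\ell^2$.
\end{enumerate}
The system is \emph{tame} if $\sfT,\sfT'\le n\log^3n$ and at most $m$ blocks are not good. For a single configuration, we use these terms with $\sigma'=\sigma$ and no marks.
\end{definition}

\begin{lemma}\label{lem:tame}
The system is tame except with negligible probability.
\end{lemma}

\begin{proof}
By~\eqref{eq:big}, the big polymers and the big bubbles meeting the slab have total size at most $n\log^3n$, except with negligible probability. Then (a) fails for $O(n\log^3n/r)=o(m)$ blocks.

If (b) or (c) fails for $m/4$ blocks, it fails for some $j\ge cm$ blocks whose squares $B^+$ are more than $r$ apart. There are $n^{O(j)}$ choices of these blocks and of two layers for each. For (c), the probability of a given choice is at most $2e^{-j\ell^2/(2r)}$ by~\eqref{eq:small}.

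For (b), there are $n^{O(j)}C^{jr}$ choices of the $j$ connected sets. Let $Y$ be their union. If all its columns are defects, then one of the five causes accounts for $|Y|/5$ of them, and requires walls, bubbles or marks of total size at least $|Y|/C$ that meet $Y$. By~\eqref{eq:gas}, this has probability at most $5e^{(C-\beta/C)|Y|}$. In both cases the union bound gives $e^{-cmr}$, which is negligible.
\end{proof}

\begin{lemma}\label{lem:good}
Let $B$ be good. Then $u$ is constant on $B^+$, and the following hold, as do their analogues for $\sigma'$.
\begin{enumerate}[(i)]
\item For all layers $z,z'$ in the slab, there is a connected set $G\subset B^+$ of non-defects that meets every connected subset of $B^\circ$ of diameter greater than $r$, and contains such a subset of $B$. Over $G$, the interface is flat at height $u(B)$. For $y\in\{z,z'\}$, the spins on $G\times\{y\}$ are all plus if $y<u(B)$, and all minus otherwise.
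\item For $z$ in the slab, $B\times\{z\}$ contains a connected plus (resp.\ minus) set of diameter greater than $r$ if and only if $z<u(B)$ (resp.\ $z>u(B)$).
\item Over $B$, at most $\ell^2$ cells have $\sigma^\circ$ different from the flat configuration at height $u(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (b) and planar duality, every horizontal or vertical strip of width $r$ in $B^+$ is crossed lengthwise by non-defects. Let $G$ be the component that contains all these crossings. It is connected, has diameter greater than $r$, and avoids the walls. So it is not in the hull of a small wall. Likewise $G\times\{y\}$ is not enclosed by a small bubble, and (a) excludes big ones. This gives (i), and (ii) follows.

For (iii), the component of such a cell, among such cells in its layer, avoids $G$. It is therefore surrounded in that layer by a curve of vertical faces belonging to one wall that meets $B^+$. A wall surrounds at most $|W|^2$ cells in this way.
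\end{proof}

\subsection{The rate of downward oscillations}
We use two published estimates. First, by~\cite[Cor.~5.2]{GLtight},
\begin{equation}\label{eq:alpha}
4\beta-C\le\alpha_{h+1}-\alpha_h\le4\beta+C\,.
\end{equation}
Second, \cite[Prop.~6.2]{GLdmp} (restated in~\cite[\S2]{GL23}) gives the following for a large $L\times L$ box and $\sqrt{\log L^2}\le h\le\beta^{-1/2}\log L^2$. If $E$ is the event that the interface does not reach depth $h$, then
\[
\mu_L^\mp(E)\ge\exp\big(-(1+\epsilon_\beta)L^2e^{-\alpha_h}\big)\,,\qquad \mu_L^\mp(E\cap\mathcal D)\le\exp\big(-(1-\epsilon_\beta)L^2e^{-\alpha_h}\big)\,.
\]
Here $\epsilon_\beta\to0$ as $\beta\to\infty$, and $\mathcal D$ is the event that the walls nesting each site of the bulk have diameter less than $e^{\kappa_0h}$, for a constant $\kappa_0>0$. By~\eqref{eq:depth}, $\mu_L^\mp(\mathcal D^c)\le CL^2\exp(-e^{\kappa_0h})$. Taking $L=L_{h-1}$, we get for large $h$
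\begin{equation}\label{eq:pialpha}
\tfrac12e^{-\alpha_{h+1}}\le\pi_h\le2e^{-\alpha_{h+1}}\,.
\end{equation}
Consequently $\lambda_{n,k}/\lambda_{n,k+1}\in[e^{4\beta-C},e^{4\beta+C}]$ for large $k$, and
\begin{equation}\label{eq:lambdas}
\lambda_{n,h_n^*-1}\ge e^{2\beta-C}\,,\qquad e^{-2\beta-C}\le\lambda_{n,h_n^*}\le e^{2\beta+C}\,,\qquad\lambda_{n,h_n^*+1}\le e^{-2\beta+C}\,.
\end{equation}

\section{Replacing the floor by a potential}\label{sec:floor}

The goal of this section is Proposition~\ref{prop:floor}, which trades the floor for a function of the profile. From now on we shift the picture so that the floor is at height $0$ and the boundary conditions change sign at height $\sfh$. Thus $\mufloor=\mu^\sfh(\cdot\mid F)$, where $\mu^\sfh=\mu_{\Lambda_n}^\sfh$ and $F=\{\cI\subset\R^2\times[0,\infty)\}$. For $\sfh\ge\log n$ we have $\mu^\sfh(F)\ge\frac12$ by~\eqref{eq:depth}, so in this section we assume $\sfh\le\log n$.

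Let $\cV^\circ$ be the set of columns $x$ with $\sigma^\circ_{(x,-1/2)}=-1$. Let $\cV$ be the set of $x$ such that $(x,-\frac12)$ is in the infinite $*$-cluster of minus spins. That cluster lies on the minus side of $\cI$, and contains every minus cell that has a face in $\cI$. Hence $\cV\subset\cV^\circ$, and $\cV$ contains every column of $\cV^\circ$ adjacent to the complement of $\cV^\circ$. Therefore
\[
F=\{\cV^\circ=\emptyset\}=\{\cV=\emptyset\}\,,
\]
and turning spins to plus can only shrink $\cV$.

Take a configuration in $F$ with boundary height $\sfh+1$. Lower the boundary height to $\sfh$, and turn to plus the $O(n)$ cells that are $*$-adjacent to the changed boundary cells. The result is in $F$, so
\begin{equation}\label{eq:lift}
\mu^{\sfh+1}(F)\le e^{C_\beta n}\mu^\sfh(F)\,,\qquad\text{and by iteration}\qquad\mu^\sfh(F)\ge e^{-C_\beta n\log n}\,.
\end{equation}
In particular, events that are negligible under $\mu^\sfh$ remain so under $\mufloor$.

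\subsection{The cost of the floor at a given height}
Let $O$ be a bounded open set whose complement is a union of lattice edges and columns, and which contains the hull of every small polymer that it contains. Consider the gas of small polymers in $O$. Let $q_h(O)$ be the probability that its interface, based at height $h$, stays at height at least $0$ over $O$. This is nondecreasing in $h$.

\begin{lemma}\label{lem:a}
There are numbers $a_h$, $h\ge h_0$, depending on $n$ and nonincreasing in $h$, such that $0\le a_h\le e^{-(4\beta-C)h}$ and
\[
\big|\log q_h(O)+a_h|O|\big|\le e^{-(4\beta-C)h}|\partial O|\,.
\]
Moreover $a_h=(1+o(1))\pi_h$ uniformly in $h_0\le h\le2\log n$.
\end{lemma}

\begin{proof}
For a small polymer $\gamma$, let $O_i$ be the bounded components of the complement of its support, and let $j_i$ be the height of its interface over $O_i$. Set
\[
\zeta_h(\gamma)=\zeta(\gamma)\one\{\gamma\text{ has depth at most }h\}\prod_i\frac{q_{h+j_i}(O_i)}{q_h(O_i)}\,.
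\]
Summing over the outermost polymers and inducting on $O$ shows that $q_h(O)=Z(O;\zeta_h)/Z(O;\zeta)$, where $Z$ is the partition function of small polymers.

By~\eqref{eq:depth}, $1-q_j(O_i)\le C|O_i|e^{-(4\beta-C)j}$. Also $\sum_i|O_i|\le|\gamma|^2\le r^2$ and $e^{-(4\beta-C)h_0}\le n^{-0.09}$, so $0\le\zeta_h\le2\zeta$. The depth of $\gamma$ and each $|j_i|$ are at most $\fm(\gamma)/4$, whence
\[
|\zeta_h(\gamma)-\zeta(\gamma)|\le C\zeta(\gamma)|\gamma|^2e^{-(\beta-C)(4h-\fm(\gamma))}\,.
\]
By~\eqref{eq:S}, it follows that $\sum_{\gamma\ni p}|\zeta_h-\zeta|(\gamma)e^{2|\gamma|}\le e^{-(4\beta-C)h}$. With $\zeta^s=\zeta+s(\zeta_h-\zeta)$,
\[
\log q_h(O)=\int_0^1\sum_{\gamma\subset O}(\zeta_h-\zeta)(\gamma)\,\frac{Z(O\setminus\gamma;\zeta^s)}{Z(O;\zeta^s)}\,ds\,.
\]
The ratio lies in $[0,1]$. By the cluster expansion~\cite{KP}, it is within $C|\gamma|e^{-d(\gamma,O^c)}$ of a translation invariant limit. This gives the volume term and the boundary error. Monotonicity of $a_h$ follows from that of $q_h$.

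The same computation applies to all small polymers of the box $\Lambda_{L_h}$. Only those not supported in the box have different weights, and they obey~\eqref{eq:S}. Big polymers appear in this box with probability at most $CL_h^2e^{-r}$. Hence $|a_h-\pi_h|\le e^{-(5\beta-C)h}$, which is $o(\pi_h)$ by~\eqref{eq:alpha} and~\eqref{eq:pialpha}.
\end{proof}

In particular $n^{-0.105}\le a_{h_0}\le n^{-0.09}$, and $a_{h+1}\le a_h/2$ for $h_0\le h\le\log n$. For a union of blocks $\cL$ that contains every block not inside $\Lambda_n$, define the potential
\[
V_\cL(u)=\sum_{x\notin\cL}a_{u(x)\vee h_0}\,.
\]
A \emph{boundary block} of $\cL$ is one of its blocks that is adjacent to its complement.

Let $\cL_0$ be the union of the blocks $B$ such that $B^+$ meets a big polymer or is not contained in $\Lambda_n$. Let $\cL_1$ be $\cL_0$ together with the blocks on which $u<h_0$. Every boundary block of $\cL_1$ is in $\cL_0$. By~\eqref{eq:big}, except with negligible probability at most $m$ blocks of $\cL_0$ meet $\Lambda_n$, and we assume this below.

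Suppose that $\cL\supset\cL_0$ is determined by the big polymers and has at most $2m$ boundary blocks. Reveal the polymers that meet $\cL$, and all polymers in the hulls of the small ones among them. Call this information $\cF_\cL$, and let $O$ be the complement of $\cL$ and of these hulls. Then $\cF_\cL$ determines $u$, and determines $\cI$ over $O^c$. Given $\cF_\cL$, the other polymers form the gas of small polymers in $O$, based on each component of $O$ at the constant value that $u$ takes there. Both $|\partial O|$ and $|\cL^c\setminus O|$ are $O(m\ell^2)$, and $m\ell^2n^{-0.09}=o(n)$. So by Lemma~\ref{lem:a},
\begin{equation}\label{eq:cond}
\P\big(\cI\text{ stays at height}\ge0\text{ over }O\mid\cF_\cL\big)\le e^{-V_\cL(u)+o(n)}\,,\quad\text{with equality if }\cL\supset\cL_1\,.
\end{equation}

\begin{lemma}\label{lem:apriori}
Under $\mufloor$, we have $|\cL_1\cap\Lambda_n|\le n^{1.11}$ except with negligible probability. There is $T=T(\beta)$ such that with $\mufloor$-probability at least $1-e^{-n}$, for all $h_0\le k\le\log n$,
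\begin{equation}\label{eq:apriori}
\sum_{x\in\Lambda_n}(k-u(x))_+\le Tn/a_k+n^{1.6}\,.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:cond} and~\eqref{eq:lift}, the event $V_{\cL_0}(u)\ge n\log^2n$ is negligible under $\mufloor$. Since $V_{\cL_0}(u)\ge a_{h_0}|\cL_1\setminus\cL_0|$, the first claim follows.

Now apply~\eqref{eq:cond} with $\cL_1$, once as an upper bound and once as a lower bound for the floor at $-1$. As $V_{\cL_1}(u+1)\le\frac12V_{\cL_1}(u)+o(1)$, we obtain
\[
\mu^\sfh\big(F,\,V_{\cL_1}(u)\ge Tn\big)\le e^{-Tn/2+o(n)}\mu^{\sfh+1}(F)+\negl\,.
\]
By~\eqref{eq:lift}, for large $T$ we have $V_{\cL_1}(u)\le Tn$ with the required probability. Off $\cL_1$ we have $(k-u)_+\le a_u/a_k$. On $\cL_1$, use~\eqref{eq:sob} and Cauchy--Schwarz.
\end{proof}

\subsection{Removing and restoring the floor}
Let $\fL$ be the family of sets $\cL$ as above with at most $m$ boundary blocks and $|\cL\cap\Lambda_n|\le n^{1.11}$. Then $|\fL|\le e^{O(m\log n)}=e^{o(n)}$. A set of columns is \emph{$\cL$-sparse} if it has at most $\log^5n$ columns in each block and at most $n^{0.9}$ columns in $\cL$. Two further sets will control what happens to $\cV$ when spins are exchanged:
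\begin{itemize}
\item $\cR$ is the set of $x$ such that $(x,-\frac12)$ is enclosed by a bubble of $\sigma$ of diameter at least $3h_0$.
\item $\cR'$ is the set of $x$ such that some cell within distance $3h_0+1$ of $(x,-\frac12)$ lies in a connected minus set of $\sigma'$ of diameter greater than $r$.
\end{itemize}
Let $\mathsf{In}_\cL$ be the event that $u\ge h_0$ off $\cL$ and that $\cV^\circ$ and $\cR$ are $\cL$-sparse. Let $\mathsf{Out}_\cL$ be the event that $u\ge h_0$ off $\cL$ except in $O(m)$ blocks, and that $\cV$ is covered by three $\cL$-sparse sets.

\begin{proposition}\label{prop:floor}
Let $\E$ denote expectation under $\mu^\sfh$.
\begin{enumerate}[(i)]
\item For each event $\cA$ determined by $u$, there is $\cL\in\fL$ with
\[
\mu^\sfh(F\cap\cA)\le e^{o(n)}\,\E\big[e^{-V_\cL(u)};\cA\cap\mathsf{In}_\cL\big]+\negl\,.
\]
\item For each $\cL\in\fL$, $\ \E[e^{-V_\cL(u)};\mathsf{Out}_\cL]\le e^{o(n)}\mu^\sfh(F)$.
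\item If $\sigma'\sim\mu^k$ with $k\ge9h_0$, then $\cR'$ is $\cL$-sparse with probability $1-o(1)$, uniformly in $\cL\in\fL$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first check sparsity for three sets: $\cV^\circ\cap O$ and $\cR$, given $\cF_{\cL_1}$ with $\cL_1=\cL$; and $\cR'$. With probability $1-o(1)$, no unrevealed polymer and no bubble meeting the slab has size $\log^2n$ or more. On that event:
\begin{itemize}
\item A column of $\cV^\circ\cap O$ requires that the unrevealed polymers whose hulls contain one of its vertices have total $\fm$ at least $4h_0$.
\item A column of $\cR$ requires a bubble with at least $12h_0$ faces around a given cell.
\item A column of $\cR'$ requires that $\cI'$ reach depth $5h_0$ over a vertex within distance $4h_0$.
\end{itemize}
By~\eqref{eq:depth} and its analogue for bubbles, the last two have probability at most $n^{-1/4}$. Markov's inequality then bounds the number of such columns in $\cL$. For $100$ columns at mutual distance at least $4\log^2n$, the polymers or bubbles involved are distinct. So in each of the three cases, the probability that all $100$ qualify is at most $n^{-8}$. There are at most $n^{4+o(1)}$ choices of $100$ columns in one block. Hence, with probability $1-o(1)$, each block contains $O(\log^4n)$ columns of each set. This proves~(iii).

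For (i), Lemma~\ref{lem:apriori} lets us assume $\cL_1\in\fL$, and we keep the value $\cL$ of $\cL_1$ that contributes most. Condition on $\cF_{\cL_1}$. If $\cI$ goes below $0$ over $O^c$, then $F$ fails. Otherwise $F$ has conditional probability at most $e^{-V_\cL(u)+o(n)}$ by~\eqref{eq:cond}, while $\mathsf{In}_\cL$ has conditional probability at least $\frac12$ by the previous paragraph.

For (ii), note that on $\mathsf{Out}_\cL$ every $*$-connected subset of $\cV$ has $O(\log^5n)$ columns. The outer boundary of each component of $\cV^\circ$ is such a subset, so $\cV^\circ$ lies within distance $O(\log^5n)$ of $\cV$. Use the revealing procedure with $\widetilde\cL=\cL\cup\cL_1$. On $\mathsf{Out}_\cL$, the set $O^c$ is covered by $\cL$ and $O(m)$ further blocks. Hence $|\cV^\circ\setminus O|\le n^{0.992}$, and this event is $\cF_{\widetilde\cL}$-measurable. Since $V_{\widetilde\cL}\le V_\cL$, the equality in~\eqref{eq:cond} gives
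\[
\E\big[e^{-V_\cL(u)};\mathsf{Out}_\cL\big]\le e^{o(n)}\mu^\sfh\big(|\cV^\circ|\le n^{0.992}\big)+\negl\,.
\]
Finally, turning the cells $\cV\times\{-\frac12\}$ to plus maps this last event into $F$. The change in energy and the logarithm of the multiplicity are both $o(n)$.
\end{proof}

\section{Sorting a pair of interfaces}\label{sec:sort}

In this section we show that two profiles can be replaced by their minimum and maximum at little cost. Let $\sigma\sim\mu_\Lambda^k$ and $\sigma'\sim\mu_{\Lambda'}^{k'}$ be independent.

\begin{definition}\label{def:sort}
Let $D\subset\Lambda\cap\Lambda'$ be a set of columns. A pair $(\tilde\sigma,\tilde\sigma')$ is a \emph{$D$-sorting} of $(\sigma,\sigma')$ if:
\begin{enumerate}[(S1)]
\item It is obtained by exchanging the two spins on a finite set $\cK$ of cells over $D$. On $\cK$ we have $\sigma=+1$ and $\sigma'=-1$, and each connected component of $\cK$ has diameter greater than $r$.
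\item All four configurations have $\sfT\le n\log^3n$. Outside $O(m)$ blocks,
\[
(\tilde u,\tilde u')=(u\wedge u',\,u\vee u')\ \text{ on }D\,,\qquad(\tilde u,\tilde u')=(u,u')\ \text{ off }D\,.
\]
\end{enumerate}
\end{definition}

By~\eqref{eq:sob} and Cauchy--Schwarz, the identities in (S2) hold up to an error of $n^{1.6}$ in $L^1$.

We use two kinds of domains. For a \emph{global} sorting, $\Lambda=\Lambda'=D$ and $k\le k'$, and we put $\mathrm{cut}=0$. For a \emph{local} sorting, we are given a set that is convex or is the $n$-fold dilate of a fixed polygon. Let $D_t$ consist of the columns whose centers have signed distance at most $t$ from it. The parameter $t$ ranges over an interval $[t_0,t_0+w]$ with $w\ge n^{0.9}$ and $D_{t_0+w}\subset\Lambda\cap\Lambda'$, and we put
\[
\mathrm{cut}=\frac1w\sum_{x\in D_{t_0+w}\setminus D_{t_0}}(u(x)-u'(x))_+\,.
\]
In the local case, a sorting means a $D_t$-sorting for some such $t$.

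\begin{proposition}\label{prop:sort}
Let $\Theta,\Theta'$ be nonnegative functions of pairs, with $\Theta\le e^{O(n)}$. Suppose that $\mathrm{cut}\le N=O(n)$ wherever $\Theta>0$, and that $\Theta'(\tilde\sigma,\tilde\sigma')\ge\Theta(\sigma,\sigma')$ whenever $(\tilde\sigma,\tilde\sigma')$ is a sorting of $(\sigma,\sigma')$. Then
\[
\E\,\Theta\le\exp\big(C_\beta N+n^{0.995}\big)\,\E\,\Theta'+\negl\,.
\]
\end{proposition}

\begin{proof}
\emph{The exchange.} Fix $D$, and put $\chi=(\sigma-\sigma')/2$. Call an edge between two cells over $D$ \emph{open} if it is unmarked and $\chi$ takes the same nonzero value at its ends. Let $\omega$ be the set of open edges, and consider the weight of $(\sigma,\sigma',\omega)$. An edge over $D$ with $\chi\ne0$ at both ends contributes $1-e^{-2\beta}$ if it is open. If it is not open it contributes $e^{-2\beta}$, whatever the signs of $\chi$. An edge with $\chi=0$ at some end contributes a factor that does not depend on the signs of $\chi$.

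Exchanging the spins on a finite union $\cK$ of open clusters reverses $\chi$ there. It therefore multiplies the weight by at least $e^{-2\beta b}$, where $b$ is the number of edges from $\cK$ to cells not over $D$ with the same value of $\chi$ at both ends.

By Lemma~\ref{lem:tame}, we may assume that the system is tame. Let $\cS$ be the set of pairs $(B,z)$ with $B$ good, $B^+\subset D$ and $u'(B)<z<u(B)$. Let $\cK$ be the union of the open clusters that contain a connected subset of $B\times\{z\}$ of diameter greater than $r$, for some $(B,z)\in\cS$. By Lemma~\ref{lem:good}, these are exactly the clusters of the sets $G\times\{z\}$. So $\chi=1$ on $\cK$. Since $\sigma^\circ$ is constant on each cluster of $\sigma$, and likewise for $\sigma'$, we have $\cK\subset\cK^*$. Here $\cK^*$ is the union of those components of $\{\sigma^\circ=+1,\sigma'^\circ=-1\}$ whose projections have diameter greater than $r$. In particular $\cK$ is finite and lies in the slab, and (S1) holds.

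For fixed $D$ and $\cS$, the set $\cK$ is a function of $\omega$, so the exchange is injective. The set $\cS$ is determined by the blocks that are not good and by the values of $u,u'$ on the $O(m)$ components of good blocks. Thus there are $e^{O(m\log n)}$ possibilities for it.

\emph{The cost.} For a global sorting, $\chi\le0$ outside the box, so $b=0$. For a local sorting we bound the number of cells of $\cK^*$ over each block.

If $B$ is good and $u(B)\le u'(B)$, there are none. Indeed, the projection of a component with a cell over $B$ would meet $G$, and over $G$ both interfaces are flat. If $B$ is good and $u(B)>u'(B)$, there are at most $3\ell^2(u(B)-u'(B))$ by Lemma~\ref{lem:good}(iii).

Let $U$ be the union of the other blocks, so $|U|\le m\ell^2$. A cell of $\cK^*$ either lies between heights $k$ and $k'$, or is surrounded in its layer by vertical faces of one wall of $\cI$ or $\cI'$. A wall surrounds at most $\min\{|W|^2,|U|^{1/2}|W|\}$ cells over $U$, and $O(|U|)$ small walls come within distance $r$ of $U$. So $\cK^*$ has $O(r^2|U|+|U|^{1/2}n\log^3n)\le n^{1.55}$ cells over $U$.

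The blocks that meet $\partial D_{t_0}$ or $\partial D_{t_0+w}$ have area $O(n\ell)$, and by~\eqref{eq:sob} they contribute at most $n^{1.55}$ to $\sum(u-u')_+$. Each column borders $D_t$ for at most two integers $t$. Averaging over $t$, we find one for which $b\le C(N+n^{0.7})$. We use $D=D_t$ for the first such $t$.

\emph{The new profiles.} Suppose that $\tilde\sigma$ and $\tilde\sigma'$ are each tame. Let $B$ be good for the original system and for each of them, with $B^+\subset D$. By construction, $\tilde\sigma$ is plus on $G\times\{z\}$ if $z<u(B)\wedge u'(B)$, and minus there otherwise. Lemma~\ref{lem:good}(ii) for $\tilde\sigma$ then gives $\tilde u(B)=u(B)\wedge u'(B)$. The argument for $\tilde u'$, and for blocks with $B^+\cap D=\emptyset$, is the same. Only $O(m)$ blocks are left out, so (S2) holds.

Now sum over $t$ and $\cS$. The images for which $\tilde\sigma$ or $\tilde\sigma'$ is not tame contribute a negligible amount, by Lemma~\ref{lem:tame}.
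\end{proof}

\section{Large deviations of the interface without a floor}\label{sec:ldp}

Let $Q_s=sQ$. For $M\in\mathbb N$, consider the law of the rescaled profile $u(n\,\cdot)\in L^1(\R^2;\Z)$ under $\mu^0_{\Lambda_{Mn}}$. By~\eqref{eq:sob} and~\eqref{eq:big}, these laws are exponentially tight at speed $n$. Hence every sequence of $n$ has a subsequence along which they satisfy, for each $M$, a large deviation principle with speed $n$ and a good rate function $I_M$. Fix such a subsequence. The same two bounds, together with reflection symmetry, give
\begin{equation}\label{eq:coercive}
I_M(f)\ge(\beta-C)\TV(f)\,,\qquad I_M(0)=0\,,\qquad I_M(-f)=I_M(f)\,,
\end{equation}
where $\TV$ is now the $\ell^1$ total variation. For a norm $\tau$, write
\[
\Per(A)=\int_{\partial^*A}\tau(\nu)\,d\mathcal H^1\,,\qquad\cP(A)=\inf\{\Per(A'):A'\supset A\}\,,
\]
where $\partial^*A$ is the reduced boundary and $\nu$ its normal; see~\cite{AFP}. Our goal in this section is the following.

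\begin{theorem}\label{thm:ldp}
There is a norm $\tau$, independent of the subsequence and invariant under the lattice symmetries, such that $(\beta-C)\|\cdot\|_1\le\tau\le(\beta+C)\|\cdot\|_1$ and:
\begin{enumerate}[(a)]
\item $I_1(f)\ge\sum_{j\ge1}\big[\cP(\{f\ge j\})+\cP(\{f\le-j\})\big]$ for every $f$;
\item $I_1(\sum_{j\le J}\one_{K_j})\le\sum_{j\le J}\Per(K_j)$ for all convex sets $Q\supset K_1\supset\dots\supset K_J$.
\end{enumerate}
\end{theorem}

We first record Proposition~\ref{prop:sort} on the macroscopic scale. Let $f,f'$ be rescaled profiles with boundary heights $k,k'$, and let $D_t$, $0\le t\le w$, be a rescaled family as in Section~\ref{sec:sort}. Apply the proposition to small balls around $f$ and $f'$, and use lower semicontinuity. We get, for some $t$,
\begin{equation}\label{eq:macro}
I_M(f-k)+I_{M'}(f'-k')\ge I_M(\tilde f-k)+I_{M'}(\tilde f'-k')-\frac{C_\beta}w\int_{D_w\setminus D_0}(f-f')_+\,.
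\end{equation}
Here $(\tilde f,\tilde f')$ equals $(f\wedge f',f\vee f')$ on $D_t$ and $(f,f')$ elsewhere. For a global sorting, the last term is absent.

Suppose that $f\ge0$ is supported in the interior of two boxes. Sorting it against $f'=0$ moves it from either box to the other at no cost. Its rate is therefore the same in any sequence of boxes that contain its support with a margin, and we denote this rate by $I(f)$. In particular, $I$ is invariant under translations and lattice symmetries.

\subsection{The step free energy}
In this subsection, scales are real numbers and are not restricted to the subsequence. Let $\eta=10^{-4}$. For a unit vector $e$, let $R(e,L,w)$ be the centered rectangle of length $L$ in direction $e$ and width $w$. For $L^{1-\eta}\le w\le L$ and $L^{-\eta}\le\epsilon\le1$, define
\[
g(e;L,w,\epsilon)=-\frac1{2L}\log\mu^0_{\Lambda_{4L}}\big(\|u-\one_{R(e,L,w)}\|_1\le\epsilon Lw\big)\,,\qquad g_L(e)=g(e;L,L^{1-\eta},L^{-\eta})\,.
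\]
Here $u$ is defined with the threshold $\lceil L^{1/100}\rceil$. For $n^{1/2}\le L\le O(n)$, replacing this threshold by $r$ changes $u$ by at most $n^{1.1}$ in $L^1$, except with negligible probability, by~\eqref{eq:sob} and~\eqref{eq:big}.

Consider the event that the only big polymer is an undecorated wall of height one around the rectangle. By Lemma~\ref{lem:polymer} and~\eqref{eq:gas}, it shows that
\begin{equation}\label{eq:gupper}
g(e;L,w,\epsilon)\le(\beta+C)(\|e\|_1+2w/L)+o(1)\,.
\end{equation}

\begin{lemma}\label{lem:loop}
Let $K$ be either $R(e,n,n^{1-\eta})$ or the $n$-fold dilate of a fixed simple polygon. Let $\Lambda$ contain the $cn$-neighborhood of $K$, and let $n^{1-4\eta}\le L\le n^{1-3\eta}$. Then
\[
-\log\mu_\Lambda^0\big(\|u-\one_K\|_1\le n^{2-2\eta}\big)\le\sum_s|s|\Big(g(e_s;L,w,\epsilon)+C_\beta\big(\epsilon+\tfrac wL\big)\Big)+O(n^{1-\eta})\,.
\]
The sum is over the sides $s$ of $K$, with directions $e_s$; for the rectangle, only the two long sides are included.
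\end{lemma}

\begin{proof}
We build a thin raised loop along $\partial K$, and then split it into two steps.

Along each side $s$, center lattice translates of $R(e_s,L,w)$ with gaps of length $3w$, staying $O(L)$ away from the corners so that their $w$-neighborhoods are disjoint. Call them $R_1,\dots,R_J$, so $J\le\sum|s|/L$. They cover $\partial K$ except for a length of $C(w/L)\sum|s|+O(n^{1-\eta})$. Let
\[
\cA_i=\Big\{\|u_-\|_1\le in^{1.6}\,,\ \big\|u-\textstyle\sum_{j\le i}\one_{R_j}\big\|_1\le i(\epsilon Lw+2n^{1.6})\Big\}\,.
\]
Then $\mu_\Lambda^0(\cA_0)\ge\frac12$. Take $\sigma\in\cA_{i-1}$, and let $\sigma'$ realize the event defining $g$ in a box centered at $R_i$. Sort $(\sigma',\sigma)$, in this order, in the $t$-neighborhoods of $R_i$ for $0\le t\le w$. The cut is at most $2\epsilon L$, and the sorting takes $\sigma$ into $\cA_i$. Since $Jn^{0.995}=O(n^{1-\eta})$, Proposition~\ref{prop:sort} gives
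\[
-\log\mu_\Lambda^0(\cA_J)\le\sum_s|s|\big(2g(e_s;L,w,\epsilon)+C_\beta\epsilon\big)+O(n^{1-\eta})\,.
\]
The negligible terms can be ignored here because of~\eqref{eq:gupper}.

Now take $\sigma\in\cA_J$, and $\sigma'\sim\mu_\Lambda^1$ with $u'\equiv1$. Sort $(\sigma',\sigma)$ in the sets at signed distance at most $t$ from $K$, for $|t|\le w/4$. The cut is at most $C(\epsilon+w/L)\sum|s|+O(n^{1-\eta})$. The new profile of $\sigma$ is within $O(nw)$ of $\one_K$, and that of $\sigma'$ is within $O(nw)$ of $1-\one_K$. By reflection, each of these two events has at most the probability in the statement. Apply Proposition~\ref{prop:sort} and take square roots.
\end{proof}

\begin{lemma}\label{lem:tau}
The limit $\tau(e)=\lim_{L\to\infty}g_L(e)$ exists. Its homogeneous extension is a norm with the symmetries and bounds stated in Theorem~\ref{thm:ldp}. Moreover:
\begin{enumerate}[(i)]
\item $I(\one_K)\le\sum_s|s|\tau(e_s)$ for every simple polygon $K$.
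\item Let $R=R(e,l,w)$ with $w\le l$, and let $f\ge0$ be supported in the $w$-neighborhood of $R$. If $\|f-\one_R\|_1\le\epsilon lw$ with $\epsilon\le\frac14$, then $I(f)\ge2l\big(\tau(e)-C_\beta(\epsilon+w/l)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the thin rectangle, Lemma~\ref{lem:loop} reads
\begin{equation}\label{eq:rec}
g_n(e)\le g(e;L,w,\epsilon)+C_\beta(\epsilon+w/L)+O(n^{-\eta})\qquad\text{for } n^{1-4\eta}\le L\le n^{1-3\eta}\,.
\end{equation}
In particular $g_n(e)\le g_L(e)+O(L^{-\eta})$. Given a large $L$, every large enough $n$ can be reached from $L$ by a chain of such steps, and the errors sum to $O(L^{-\eta})$. Thus $\limsup g_n\le g_L+O(L^{-\eta})$, and the limit exists.

Now (i) is Lemma~\ref{lem:loop} with $g=g_L$. For (ii), let $L\to\infty$ in~\eqref{eq:rec} with $w/L$ fixed and tolerance $2\epsilon$, and compute $I(f)$ in the box of side $4ln$.

Together, (i), (ii) and~\eqref{eq:gupper} give $I(\one_{R(e,1,w)})\to2\tau(e)$ as $w\to0$. The symmetries follow from those of $I$, and the bounds from~\eqref{eq:coercive} and~\eqref{eq:gupper}. Finally, approximate a thin rectangle with long side $a+b$ by polygons whose long sides are fine zigzags in the directions $a$ and $b$. By (i) and lower semicontinuity, $\tau(a+b)\le\tau(a)+\tau(b)$.
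\end{proof}

\subsection{The cost of a general layer}

\begin{lemma}\label{lem:lower}
If $f\ge0$ has compact support, then $I(f)\ge\sum_{j\ge1}\Per(\{f\ge j\})$.
\end{lemma}

\begin{proof}
A global sorting against the constant $1$ gives $I(f)\ge I(f\wedge1)+I((f-1)_+)$. So it suffices to treat $f=\one_A$, and by~\eqref{eq:coercive} we may assume that $A$ has finite perimeter. Choose a unit vector $v$ with $\nu\cdot v\ne0$ almost everywhere on $\partial^*A$. For $\delta>0$, put
\[
A^+=A\setminus(A+\delta v)\,,\qquad A^-=(A+\delta v)\setminus A\,.
\]
Sort $\one_A$ globally against $1-\one_{A+\delta v}$, which has boundary height $1$. The results are $\one_{A^+}$ and $1-\one_{A^-}$, so
\begin{equation}\label{eq:strips}
2I(\one_A)\ge I(\one_{A^+})+I(\one_{A^-})\,.
\end{equation}

Fix a small $\kappa>0$, and let $l=\delta/\kappa$. For $x\in\partial^*A$, let $R_x$ be the rectangle centered at $x+\delta v/2$, of length $l$ in the tangent direction and width $w_x=\delta|\nu(x)\cdot v|$. Let $R_x^+$ be its $w_x$-neighborhood. By De Giorgi's theorem~\cite{AFP}, the blow-ups of $A$ at $x$ converge to a half-plane. Hence if $\nu(x)\cdot v\ne0$, then for small $\delta$, one of the two signs satisfies
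\begin{equation}\label{eq:blowup}
\big|(A^\pm\triangle R_x)\cap R_x^+\big|\le3\kappa lw_x\,.
\end{equation}
By rectifiability and Egorov's theorem, this holds uniformly on a set $\Sigma\subset\partial^*A$ with $\int_\Sigma\tau(\nu)\ge\Per(A)-\kappa$. We may take $\Sigma$ to be a finite union of disjoint compact subsets of $C^1$ arcs, with $\nu$ normal to the arcs.

Along each arc, choose points $x_i\in\Sigma$ greedily, at arclength at least $(1+10\kappa)l$ apart. For small $\delta$ the sets $R_{x_i}^+$ are disjoint. Since $\tau$ is continuous,
\[
\sum_il\,\tau(\nu(x_i))\ge(1+10\kappa)^{-1}(\Per(A)-2\kappa)\,.
\]
We now extract these rectangles one at a time. For each $i$, sort what remains of $\one_{A^+}$ or $\one_{A^-}$, according to the sign in~\eqref{eq:blowup}, against a fresh copy of $0$ in the $t$-neighborhoods of $R_{x_i}$, $0\le t\le w_{x_i}$. By~\eqref{eq:blowup}, the last term in~\eqref{eq:macro} is at most $C_\beta\kappa l$. The fresh copy receives a function to which Lemma~\ref{lem:tau}(ii) applies with $\epsilon=3\kappa$. Therefore
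\[
I(\one_{A^+})+I(\one_{A^-})\ge\sum_i2l\big(\tau(\nu(x_i))-C_\beta\kappa\big)\,,
\]
where we used that $\tau$ is invariant under rotation by a right angle. Combine this with~\eqref{eq:strips} and let $\kappa\to0$.
\end{proof}

\subsection{The sides of the box}
Lemma~\ref{lem:lower} does not cover steps that run along the boundary. For those we use a monotonicity in the domain. For a cell $v$ above height $0$, let $\bar v$ be its mirror image, and let $S=\{v:\sigma_v=\sigma_{\bar v}\}$.

\begin{lemma}\label{lem:abs}
If $\Lambda\subset\Lambda'$, the law of $S$ under $\mu_\Lambda^0$ is stochastically dominated by its law under $\mu_{\Lambda'}^0$.
\end{lemma}

\begin{proof}
It suffices to treat cylinders of finite height. Put $s_v=(\sigma_{\bar v}+\sigma_v)/2$ and $t_v=(\sigma_{\bar v}-\sigma_v)/2$. The weight of a configuration is proportional to
\[
\exp\Big(\beta\sum_{v\sim v'}(s_vs_{v'}+t_vt_{v'})+\beta\,|S\cap\{z=\tfrac12\}|\Big)\,,
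\]
with $s=0$ and $t=1$ on the boundary. Given $S$, the field $s$ is a free Ising model on $S$, and $t$ is an independent Ising model on $S^c$ with plus boundary conditions. Given $S\setminus\{v\}$, the odds that $v\in S$ are a constant $c_v$ times
\[
\Big\langle\cosh\Big(\beta\sum_{v'\sim v}s_{v'}\Big)\Big\rangle\Big/\Big\langle\cosh\Big(\beta\sum_{v'\sim v}t_{v'}\Big)\Big\rangle\,,
\]
where the averages are in these two models with $v$ removed. By Griffiths' inequalities, the numerator increases with $S$. The denominator decreases when $S$ grows, and also when the spins $t$ over $\Lambda'\setminus\Lambda$ are no longer frozen to $1$. Holley's criterion now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
(a) A global sorting against $0$ gives $I_M(f)\ge I_M(f_+)+I_M(f_-)$. So let $f\ge0$, with $I_1(f)<\infty$.

Let $Y_j$ be the union of the blocks $B$ such that $S$ contains a connected subset of $B\times\{j-\frac12\}$ of diameter greater than $r$. It is increasing in $S$. By Lemma~\ref{lem:good}(i) for the layers $\pm(j-\frac12)$, it agrees with $\{|u|\ge j\}$ on good blocks. Apply Lemma~\ref{lem:abs} to the event that, for each $j\le J$, the set $Y_j$ covers all but $\epsilon n^2$ of $n\{f\ge j\}$. Let $\epsilon\to0$ and $J\to\infty$. Since $I_M$ is a good rate function, there is $\varphi$ with $|\varphi|\ge f$ and $I_M(\varphi)\le I_1(f)$.

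By~\eqref{eq:coercive}, $\|\varphi\|_1\le\|\varphi\|_2^2\le I_1(f)^2$. Sort $\varphi_\pm$ against $0$ in the sets $D_t$ between $Q_{M/2}$ and $Q_{3M/4}$. This gives sets $D^\pm\supset Q$ with
\[
I_1(f)\ge I_M(\varphi_+)+I_M(\varphi_-)\ge I(\varphi_+\one_{D^+})+I(\varphi_-\one_{D^-})-C_\beta I_1(f)^2/M\,.
\]
For each $j$, the $j$-th level sets of these two functions cover $\{f\ge j\}$. By Lemma~\ref{lem:lower}, the right-hand side is at least $\sum_j\cP(\{f\ge j\})-O(1/M)$. Let $M\to\infty$.

(b) By lower semicontinuity, we may assume that the $K_j$ are convex polygons, each in the interior of the previous one and of $Q$. Sort $J-1+\one_{K_J}$, with boundary height $J-1$, against $\sum_{j<J}\one_{K_j}$, in small neighborhoods of $K_J$. The cut vanishes, so
\[
I\Big(\sum_{j\le J}\one_{K_j}\Big)\le I\Big(\sum_{j<J}\one_{K_j}\Big)+I(\one_{K_J})\,.
\]
Conclude by induction and Lemma~\ref{lem:tau}(i).
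\end{proof}

\section{The limit shape above a floor}\label{sec:main}

\subsection{The variational problem}
For $\lambda\ge0$ and $s\le1$, put
\[
\cE_\lambda(A)=\cP(A)-\lambda|A|\,,\qquad \mathsf e_s(\lambda)=\min_{A\subset Q_s}\cE_\lambda(A)\,.
\]
For $s\lambda\ge2\tau_1$, let $K_s(\lambda)=\cW/\lambda+Q_{s-2\tau_1/\lambda}$. This set increases with $s$ and with $\lambda$, and $K_1(\lambda)=K(\lambda)$. Intersecting with a convex set does not increase $\Per$, so $\cP=\Per$ on convex sets. With $\mathsf d=4\tau_1^2-|\cW|$, Steiner's formula gives
\begin{equation}\label{eq:steiner}
|K_s(\lambda)|=s^2-\mathsf d/\lambda^2\,,\qquad\cE_\lambda(K_s(\lambda))=|\cW|/\lambda-\lambda(s-2\tau_1/\lambda)^2\,.
\end{equation}
The bounds on $\tau$ give $0\le\mathsf d\le C\beta$ and $|\lambda_c-4\beta|\le C$. The next lemma is essentially in~\cite{SS}. We include a proof that works for any norm with the lattice symmetries.

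\begin{lemma}\label{lem:var}
The minimizers of $\cE_\lambda$ in $Q_s$ are $\emptyset$ if $s\lambda<\lambda_c$; $K_s(\lambda)$ if $s\lambda>\lambda_c$; and both of these if $s\lambda=\lambda_c$. For each $\delta>0$ there is $c>0$ such that every $A\subset Q_s$ at distance at least $\delta$ from all minimizers has $\cE_\lambda(A)\ge\mathsf e_s(\lambda)+c$.
\end{lemma}

\begin{proof}
We have $\cE_\lambda(A)=\Per(A')-\lambda|A'|+\lambda|A'\setminus A|$ for some $A'$ with $A\subset A'\subset Q_s$. By this and compactness of sets of bounded perimeter, it suffices to find the minimizers of $\Per(A)-\lambda|A|$. We may assume $\lambda>0$.

Let $A$ be a nonempty minimizer. The convex hull of an indecomposable component of $A$ has no larger perimeter, since the outer boundary of the component is a Jordan curve~\cite{ACMM}. So the components $A_i$ are convex, and each has nonpositive energy.

For convex $A$, write $A^t=\{y:y+t\cW\subset A\}$. Since $A^t+t\cW\subset A$, we have $\Per(A^t)\le\Per(A)-2t|\cW|$ whenever $A^t\ne\emptyset$. For such $t$, the coarea formula $|A|=|A^t|+\int_0^t\Per(A^\theta)\,d\theta$ yields
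\[
t\Per(A)-|A|\ge t^2|\cW|-|A^t|\,.
\]
If the largest such $t$ were less than $1/\lambda$ for some $A_i$, this would show that $A_i$ has positive energy. So we may take $t=1/\lambda$ for every component. The sets $A_i^t$ are disjoint subsets of $(Q_s)^t$, whence
\[
t\big(\Per(A)-\lambda|A|\big)\ge t^2|\cW|-|(Q_s)^t|=t\,\cE_\lambda(K_s(\lambda))\,.
\]
By~\eqref{eq:steiner}, the right-hand side is positive for $s\lambda<\lambda_c$, zero for $s\lambda=\lambda_c$, and negative for $s\lambda>\lambda_c$. Equality forces a single component with $A^t=(Q_s)^t$ and $\Per(A)=\Per(A^t+t\cW)$. Then $A$ contains $K_s(\lambda)$ and has the same perimeter and energy, so $A=K_s(\lambda)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:shape}}
If $\sfh>\log n$, then $\mu^\sfh(F)\ge\frac12$, and the theorem follows from~\eqref{eq:sob} and~\eqref{eq:big}. Assume that $\sfh\le\log n$. Arguing by contradiction, it suffices to prove an exponential bound along a subsequence of any given sequence of pairs $(n,\sfh)$. We may therefore fix rate functions as in Section~\ref{sec:ldp}, and assume that we are in one of two cases.
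\begin{itemize}
\item Case I: $\sfh-h_n^*$ is bounded below. Put $k=\sfh$.
\item Case II: $\sfh-h_n^*\to-\infty$. Put $k=h_n^*-J$, for a large constant $J$ chosen below.
\end{itemize}
In both cases $k\ge9h_0$ and $k\ge\sfh$. We may also assume that the limits $\lambda_j=\lim\lambda_{n,k+j}$ exist for all $j\ge1$, and in Case~II for every $J$. They decrease at least geometrically in $j$. Let $K_j^*$ be the largest minimizer of $\cE_{\lambda_j}$ in $Q$. Write $f=u(n\,\cdot)-k$, so that $A_{k+j}=\{f\ge j\}$, and put
\[
\sfG(f)=\sum_{j\ge1}\lambda_j|\{f\ge j\}|\,.
\]
This is bounded and continuous. By Lemma~\ref{lem:a}, uniformly in $u$,
\begin{equation}\label{eq:G}
\sum_{x\in\Lambda_n}(a_k-a_{u(x)\vee k})=n\,\sfG(f)+o(n)\,.
\end{equation}
Let $\sigma'\sim\mu^k$ be an independent configuration with no floor, and let $f'=u'(n\,\cdot)-k$. By Theorem~\ref{thm:ldp}(a) and Varadhan's lemma, for every closed set $\cB'$,
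\begin{equation}\label{eq:varadhan}
\E\big[e^{n\sfG(f')};f'\in\cB'\big]\le\exp\Big(o(n)-n\inf_{\varphi\in\cB'}\Big[\sum_{j\ge1}\cE_{\lambda_j}(\{\varphi\ge j\})+\cP(\{\varphi<0\})\Big]\Big)\,.
\end{equation}

\medskip\noindent\emph{Step 1: a comparison inequality.}
Let $\cA$ be an event determined by $u$, and take $\cL$ from Proposition~\ref{prop:floor}(i). Let $\cB$ be an event for $\sigma'$. We sort $\sigma\in\cA\cap\mathsf{In}_\cL$ and $\sigma'\in\cB$ in one of two ways.
\begin{itemize}
\item \emph{Lowering} is a global sorting of $(\sigma,\sigma')$. Here we require that, on $\cB$, the set $\cR'$ is $\cL$-sparse and $u'\ge k$ outside $m$ blocks.
\item \emph{Raising} is a sorting of $(\sigma',\sigma)$, with cut at most $N$.
\end{itemize}
In both, $\tilde\sigma$ denotes the new state of $\sigma$, and $\tilde\sigma'$ that of $\sigma'$. We claim that if $\tilde f'$ always lies in $\cB'$, then
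\begin{equation}\label{eq:compare}
\mufloor(\cA)\;\E\big[e^{n\sfG(f')};\cB\big]\le e^{C_\beta N+o(n)}\,\E\big[e^{n\sfG(f')};f'\in\cB'\big]+\negl\,,
\end{equation}
where $N=0$ for lowering.

First, $\tilde\sigma\in\mathsf{Out}_\cL$. The condition on $\tilde u$ follows from (S2). For raising we have $\tilde\sigma\ge\sigma$, so $\cV(\tilde\sigma)\subset\cV^\circ(\sigma)$. For lowering we have
\[
\cV(\tilde\sigma)\subset\cV^\circ(\sigma)\cup\cR\cup\cR'\,.
\]
Indeed, let $x$ lie outside this union. By (S1), no cell of $\cK$ is within distance $3h_0+1$ of $(x,-\frac12)$. If this cell is minus in $\sigma$, then it is enclosed by a bubble of diameter less than $3h_0$, along with its $*$-cluster. That cluster does not touch $\cK$, so it is still finite in $\tilde\sigma$.

Second,
\begin{equation}\label{eq:potential}
-V_\cL(u)+n\sfG(f')\le-V_\cL(\tilde u)+n\sfG(\tilde f')+o(n)\,.
\end{equation}
To see this, use~\eqref{eq:G} and compare column by column. The exceptional blocks contribute $O(m\ell^2a_{h_0})=o(n)$, and the columns of $\cL$ contribute $O(n^{1.11}a_k)=o(n)$. At any other column, the values of $u$ and $u'$ are either unchanged or exchanged. In lowering, an exchange has $u>u'\ge k$, and the two terms change by opposite amounts. In raising it has $u<u'$. Then $-V_\cL$ gains $a_{u\vee h_0}-a_{u'\vee h_0}$, while $n\sfG$ loses $a_{u\vee k}-a_{u'\vee k}$, which is no larger.

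Now apply Proposition~\ref{prop:sort} with $\Theta$ equal to $e^{-V_\cL(u)+n\sfG(f')}$ on $\{\sigma\in\cA\cap\mathsf{In}_\cL,\ \sigma'\in\cB\}$. For $\Theta'$ take $e^{o(n)}$ times the same function on $\{\sigma\in\mathsf{Out}_\cL,\ f'\in\cB'\}$. Both expectations factorize. Proposition~\ref{prop:floor}(i)--(ii) and~\eqref{eq:lift} then give~\eqref{eq:compare}.

\medskip\noindent\emph{Step 2: the layers are not too large.}
Fix $j\ge1$ and $\delta>0$, and let $\cA=\{|A_{k+j}\setminus K_j^*|\ge\delta\}$. Put $f^*=\sum_i\one_{K_i^*}$. Let $Y_i$ be the union of the blocks $B\subset\Lambda_n$ such that $B\times\{k+i-\frac12\}$ contains a connected plus set of $\sigma'$ of diameter greater than $r$. For a small $\epsilon'>0$, consider three increasing events for $\sigma'$:
\begin{enumerate}[(1)]
\item $\sum_{i:K_i^*\ne\emptyset}\lambda_i|Y_i|\ge(\sfG(f^*)-\epsilon')n^2$;
\item the layer $k-\frac12$ contains no connected minus set of diameter greater than $r$;
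\item $\cR'$ is $\cL$-sparse.
\end{enumerate}
By Lemma~\ref{lem:good}(ii) and Theorem~\ref{thm:ldp}(b), the first has probability at least $\exp(-n\sum_i\Per(K_i^*)-o(n))$. The second has probability $1-o(1)$, since with that probability $u'\equiv k$ and all blocks are good. So does the third, by Proposition~\ref{prop:floor}(iii).

Let $\cB$ be the intersection of these events with the event that $\sigma'$ is tame. On $\cB$ we have $u'\ge k$ on good blocks, and $\sfG(f')\ge\sfG(f^*)-2\epsilon'$. By the FKG inequality for $\mu^k$,
\[
\E\big[e^{n\sfG(f')};\cB\big]\ge\exp\Big(-n\sum_i\mathsf e_1(\lambda_i)-3\epsilon'n\Big)\,.
\]
After lowering, $\tilde f'=f\vee f'$ up to $o(1)$ in $L^1$. So we may take $\cB'=\{\varphi:|\{\varphi\ge j\}\setminus K_j^*|\ge\delta/2\}$. By Lemma~\ref{lem:var}, the infimum in~\eqref{eq:varadhan} is at least $\sum_i\mathsf e_1(\lambda_i)+c$. With $\epsilon'=c/6$, inequality~\eqref{eq:compare} gives $\mufloor(\cA)\le e^{-cn/3}$.

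\medskip\noindent\emph{Step 3: the layers are not too small.}
Fix a level $k+j$ with $\lambda_j\ge\lambda_c$. In Case~II we keep $k+j-h_n^*$ fixed as $J$ varies, so that $\lambda_j$ does not depend on $J$. Let $\cA$ be the event that~\eqref{eq:apriori} holds and that $A_{k+j}\cap K_j^*$ is at distance at least $\delta$ from every minimizer of $\cE_{\lambda_j}$ in $Q$. Let $c$ be the constant of Lemma~\ref{lem:var} for $s=1$, $\lambda_j$ and $\delta/2$.

Choose $0<\xi<\delta/8$ so small that $4\lambda_j\xi\le c/4$, and that $s=1-\xi$ satisfies $s\lambda_c\ge2\tau_1$ and $s\lambda_i>\lambda_c$ whenever $\lambda_i>\lambda_c$. This choice does not depend on $J$. For $0<\epsilon'<\delta/8$, put
\[
f^\xi=\sum_{i:\lambda_i\ge\lambda_c}\one_{K_s(\lambda_i)}\,,\qquad\cB=\{\|f'-f^\xi\|_1\le\epsilon'\}\,.
\]
By Lemma~\ref{lem:var}, the $i$-th level set of $f^\xi$ has energy $\mathsf e_s(\lambda_i)$, except for at most one index with $\lambda_i=\lambda_c$. For that index the excess is at most $2\lambda_c\xi$. Also $|K_j^*\setminus K_s(\lambda_j)|\le2\xi$, and $\cE_{\lambda_j}(K_s(\lambda_j))\le\mathsf e_1(\lambda_j)+2\lambda_j\xi$. With
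\[
\mathsf E=\mathsf e_1(\lambda_j)+\sum_{i\ne j}\mathsf e_s(\lambda_i)\,,
\]
Theorem~\ref{thm:ldp}(b) therefore gives $\E[e^{n\sfG(f')};\cB]\ge\exp(-n(\mathsf E+c/4)-o(n))$.

We now raise. In Case~I the boundary heights agree, so we sort globally and $N=0$. In Case~II we sort in the $t$-neighborhoods of $nQ_s$, for $0\le t\le\xi n/4$. Since $f^\xi=0$ off $Q_s$, the bound~\eqref{eq:apriori} lets us take
\[
N=\frac{4n}\xi\Big(\epsilon'+\frac T{na_k}+o(1)\Big)\,.
\]
As $\liminf_nna_k\to\infty$ when $J\to\infty$, we have $C_\beta N\le cn/4$ for large $J$ and small $\epsilon'$.

In both cases, $\tilde f'_+$ is within $2\epsilon'$ of $f_+\wedge f^\xi$ in $L^1$. So we may let $\cB'$ consist of those $\varphi$ such that $\int_{Q\setminus Q_s}\varphi_+\le2\epsilon'$ and $\{\varphi\ge j\}$ is at distance at least $\delta/2$ from every minimizer. For such $\varphi$, level $j$ has energy at least $\mathsf e_1(\lambda_j)+c$. Since $\cP$ is monotone, each other level $i$ has energy at least $\mathsf e_s(\lambda_i)-2\epsilon'\lambda_i$. With $J$ fixed and $\epsilon'$ small, the infimum in~\eqref{eq:varadhan} is thus at least $\mathsf E+3c/4$. By~\eqref{eq:compare}, $\mufloor(\cA)\le e^{-cn/5}$.

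In Case~I, the same argument applies to $\cA=\{|\{f<0\}|\ge\delta\}$. After raising, $|\{\tilde f'<0\}|\ge\delta/2$. The last term in~\eqref{eq:varadhan} is then at least a constant times $\sqrt\delta$, by the isoperimetric inequality, and this plays the role of $c$.

\medskip\noindent\emph{Step 4: conclusion.}
By Steps~2 and~3, except with exponentially small probability, each fixed level set $A_{k+j}$ is within $2\delta$ of a minimizer of $\cE_{\lambda_j}$. Lemma~\ref{lem:var} and the continuity of $\lambda\mapsto K(\lambda)$ turn this into the assertion of the theorem for that level, because $\lambda_{n,k+j}/\lambda_c=n/n_{k+j}$.

Only finitely many levels need to be checked, since the sets $A_i$ are nested. The level $\max\{\sfh,h_n^*\}+1$ is nearly empty by~\eqref{eq:lambdas}, and hence so are all higher levels. In Case~I, the level $\sfh$ nearly fills $Q$ by Step~3, and hence so do all lower levels. In Case~II, the level $h_n^*-J_0$ nearly fills $Q$ for a large constant $J_0$, by~\eqref{eq:apriori}. So do all lower levels, and so do their shapes $K(\lambda_{n,i})$ by~\eqref{eq:steiner}. \qed

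\subsection{Proof of Theorem~\ref{thm:height}}
By~\eqref{eq:small} and~\eqref{eq:big}, except with negligible probability the small walls have $\sum|W|^2\le e^{-3\beta}n^2$ and $\sfT\le n\log^3n$. Then $\cI$ is flat at height $u$ over all but $3e^{-3\beta}n^2$ columns. It remains to read $u$ off from Theorem~\ref{thm:shape}, applied with an error less than $\min\{\epsilon,e^{-3\beta}\}$.

By~\eqref{eq:lambdas}, $\lambda_{n,h_n^*+1}<\lambda_c/2$ and $\lambda_{n,h_n^*-1}\ge e^{2\beta-C}$. If $\sfh\ge h_n^*$, then $A_\sfh$ is nearly $Q$ and $A_{\sfh+1}$ is nearly empty. If $\sfh<h_n^*$, then $A_{h_n^*+1}$ is nearly empty, and by~\eqref{eq:steiner} the set $A_{h_n^*-1}$ misses an area of at most $C\beta e^{-4\beta}+e^{-3\beta}$. This proves (1).

For (2), the level $\max\{k,\sfh\}+1$ is nearly empty. The level $\max\{k,\sfh\}$ misses an area of at most $\mathsf d/\lambda_c^2+e^{-3\beta}\le C/\beta$. \qed

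\end{document}
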